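\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{thmL}{Theorem}
\renewcommand{\thethmL}{\Alph{thmL}}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mi}{\mathsf{i}}
\newcommand{\mq}{\mathsf{q}}
\newcommand{\mf}{\mathsf{f}}
\newcommand{\mn}{\mathsf{n}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\stage}[1]{\medskip\noindent\textbf{\textit{#1}}\par\nobreak\smallskip}

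\title{Ball and chain coexistence for the Wiener sausage under tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Brownian motion in $\R^d$, $d\ge2$, penalized by the volume of its Wiener sausage or, more generally, by an annealed Poissonian potential. This self-attracting polymer is collapsed under a weak drift and stretched under a strong one. It has been predicted that the two phases coexist as a ``ball and chain'' when the endpoint is held at an intermediate distance. We prove this prediction. If the endpoint is pinned at $\te vt$, where $v$ is the critical velocity and $0<\te<1$, then the scaled path runs at velocity $v$, stops exactly once for a fraction $1-\te$ of the time, and runs again. The stop is uniformly located along the chain, and its occupation measure is that of a Donsker--Varadhan ball. We also find the second-order term of the pinned partition function. Along the way we show that the motion is ballistic and obeys an invariance principle at the critical drift, a continuum counterpart of a theorem of Ioffe and Velenik.
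\end{abstract}

\section{Introduction}

Brownian motion penalized by the volume of its sausage has been studied since the work of Donsker and Varadhan \cite{DV}; the monograph \cite{Sz98} gives an account of the theory. The model describes a particle conditioned to survive among random traps. It is also one of the simplest models of a polymer in a poor solvent, and in that interpretation a drift is a force pulling on the free end.

Let $X$ be the canonical process on $\mathcal C(\R_+;\R^d)$, with filtration $(\mathcal F_t)$, and let $P$ be Wiener measure started at $0$. Fix $d\ge2$, $\nu>0$, and a measurable $W:\R^d\to[0,\infty]$ which vanishes outside the unit ball and is not almost everywhere zero. Any bounded support reduces to this case by scaling. The \emph{obstacles} are the points of a Poisson process of intensity $\nu$, independent of $X$, and they generate the potential $V=\sum_z W(\cdot-z)$. Averaging $\exp(-\int_0^tV(X_s)\dd s)$ over the obstacles gives $e^{-\Phi_t}$, where
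$$\Phi_t=\nu\int_{\R^d}\Big(1-\exp\Big(-\int_0^tW(X_s-z)\dd s\Big)\Big)\dd z.$$
If $W=\infty$ on the unit ball, then $\Phi_t$ is $\nu$ times the volume of the Wiener sausage.

\begin{definition}
Fix a unit vector $e$ and write $\ell_s=X_s\cdot e$. For $h\ge0$ and $z\in\R^d$, the \textbf{polymer with drift $h$} and the \textbf{polymer pinned at $z$} are the probability measures on $\mathcal F_t$ given by
$$\dd Q_t^h=\frac{e^{h\ell_t-\Phi_t}}{Z_t^h}\dd P,\qquad \dd Q_{t,z}=\frac{e^{-\Phi_t}1_{\{|X_t-z|\le1\}}}{Z_{t,z}}\dd P.$$
\end{definition}

Put $\al=d/(d+2)$. Let $\lambda(\Omega)$ be the principal Dirichlet eigenvalue of $-\frac12\Delta$ in $\Omega$, and set
$$c_*=\min_{R>0}\big\{\nu|B(0,R)|+\lambda(B(0,R))\big\}.$$
We write $R_*$ for the minimizer and $\varphi$ for the $L^2$-normalized ground state of $B(0,R_*)$. For the sausage, and for bounded $W$, one has $\log Z_t^0\sim-c_*t^\al$ \cite{DV,Sz98}. The polymer without drift is collapsed: it lives in a ball of radius about $R_*t^{1/(d+2)}$, see \cite{Sz91,Bo,Po}.

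A large enough drift unfolds the ball. This transition was discussed in \cite{GP} and established for the free energy in \cite{EL}. Sznitman described it through a family of norms $(\beta_\lambda)_{\lambda\ge0}$, the annealed Lyapunov exponents.

\begin{thmL}[Sznitman \cite{Sz95}]\label{thmL:Sz}
Let $W$ be bounded. Under $Q_t^0$, the variable $X_t/t$ satisfies a large deviation principle at speed $t$ with rate function $\sup_{\lambda\ge0}(\beta_\lambda(x)-\lambda)$, and $X_t/t^\al$ satisfies one at speed $t^\al$ with rate function $\beta_0$.
\end{thmL}

More is known on the lattice. Ding, Fukushima, Sun and Xu \cite{DFSX} proved that a walk among Bernoulli obstacles stays in a ball for every subcritical drift. They also treated endpoints pinned at distance $o(t^\al)$. The critical drift was handled by Ioffe and Velenik, with related results by Kosygina and Mountford \cite{KM}.

\begin{thmL}[Ioffe--Velenik \cite{IV}, Theorem A]\label{thmL:IV}
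Weight simple random walk on $\mathbb Z^d$, $d\ge2$, by $\exp(-\sum_x\phi(l_n(x)))$. Here $l_n$ is the local time, $\phi(0)=0<\phi(1)$, and $\phi$ is nondecreasing, subadditive and sublinear. At every critical drift, the endpoint satisfies a law of large numbers with nonzero velocity and a central limit theorem.
\end{thmL}

So the velocity jumps at the transition, and no drift produces a velocity strictly between zero and the critical one. What does the polymer do if such a velocity is imposed by pinning its endpoint? Halperin and Zhulina \cite{HZ} predicted that a collapsed polymer held at fixed extension separates into a globule and a stretched string. Mehra and Grassberger \cite{MG} described the same ``tadpole'' for the lattice sausage. \autoref{thmL:Sz} cannot decide the question, because one globule and several globules have the same cost at speed $t$. To our knowledge the prediction has not been proved for this model, either on the lattice or in the continuum. We prove it here in the continuum.

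\subsection{Main Results}

Let $\tau_y$ be the first time that $\ell$ hits $y$, and define
\begin{equation}\label{eq:hc}
h_c=-\lim_{L\to\infty}\frac1L\log E\big[e^{-\Phi_{\tau_L}}\big].
\end{equation}
The limit exists in $(0,\infty)$ by Lemma \ref{lem:u}. Our first theorem constructs the stretched phase at this drift.

\begin{thm}\label{thm:1}
There exist $v\in\R^d$ with $v\cdot e>0$, a positive definite matrix $\Sigma$, and a probability measure $Q$ on $\mathcal C(\R_+;\R^d)$ with the following properties.
\begin{enumerate}
\item $Z_t^{h_c}$ converges to a limit in $(0,\infty)$ as $t\to\infty$.
\item $\displaystyle\lim_{r\to\infty}\ \sup_{t\ge r}\ \sup_{A\in\mathcal F_{t-r}}|Q_t^{h_c}(A)-Q(A)|=0$.
\item Under $Q_t^{h_c}$, the process $\big((X_{st}-stv)/\sqrt t:0\le s\le1\big)$ converges weakly to Brownian motion with covariance $\Sigma$.
\end{enumerate}
If $W$ is radial, then $v=|v|e$ and $|v|$ does not depend on $e$.
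\end{thm}

For $0<\te<1$ and $0\le u\le1$, define the \emph{run-stop-run path}
$$p_u(s)=\big(\min(s,\te u)+(s-\te u-(1-\te))_+\big)\,v,\qquad 0\le s\le1.$$
It has velocity $v$ until time $\te u$, rests for a time $1-\te$, and then has velocity $v$ again. Our main result is the following.

\begin{thm}\label{thm:2}
Let $0<\te<1$, let $z_t=\te vt$, and let $t\to\infty$.
\begin{enumerate}
\item $\log Z_{t,z_t}=-h_c\,z_t\cdot e-c_*\big((1-\te)t\big)^\al+o(t^\al)$.
\item Under $Q_{t,z_t}$, the process $(X_{st}/t:0\le s\le1)$ converges weakly to $p_U$, where $U$ is uniform on $[0,1]$.
\item Let $r_t=((1-\te)t)^{1/(d+2)}$, and let $\mathsf d$ be a metric for vague convergence of sub-probability measures on $\R^d$. Then, in $Q_{t,z_t}$-probability,
$$\inf_{x\in\R^d}\mathsf d\Big(\frac1t\int_0^t\de_{(X_s-x)/r_t}\dd s,\ (1-\te)\varphi^2(y)\dd y\Big)\longrightarrow0.$$
\end{enumerate}
\end{thm}

\begin{rem}
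\autoref{thm:1} shows that $h_c$ is the critical drift and that the transition is of first order. For $0\le h\le h_c$ we have $Z_t^h\le1+Z_t^{h_c}$, and confining the path to a ball gives $Z_t^h\ge e^{-o(t)}$. For $h>h_c$, part 3 gives $\liminf t^{-1}\log Z_t^h\ge(h-h_c)\,v\cdot e$.
\end{rem}

\begin{rem}
The endpoint limit theorems contained in \autoref{thm:1} are the continuum version of \autoref{thmL:IV}, and we have not found them in the literature. The assumption $d\ge2$ is needed, since the critical one-dimensional sausage is sub-ballistic \cite{KS}.
\end{rem}

\begin{rem}
We do not use Theorems \ref{thmL:Sz} and \ref{thmL:IV}, but we do use several known ideas. Cutting a path into irreducible pieces with a mass gap is the Ornstein--Zernike method \cite{CC,CI}. That backtracking is costly for $d\ge2$ even without killing is a key observation of \cite{IV}. The bound \eqref{eq:joint1} below is a form of the second upper bound in \autoref{thmL:Sz}, and our proof of it uses a simple coarse graining of the obstacles in the spirit of \cite{Sz98}. The truncation in \autoref{sec:2} comes from the theory of sums with stretched exponential tails \cite{Na}.
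\end{rem}

\subsection{Notation}

The \emph{level} of $x$ is $x\cdot e$, and $S(a,b)=\{x:a\le x\cdot e<b\}$. We write $\EE$ for expectation over both path and obstacles, and abbreviate $\int V(X_s)\dd s$ to $\int V$. Constants $c,C\in(0,\infty)$ may change from line to line. For a set of times $I$ and a region $S$, the \emph{cost} of $I$ in $S$ is
$$\Phi(I,S)=\nu\int_S\Big(1-\exp\Big(-\int_IW(X_s-z)\dd s\Big)\Big)\dd z,\qquad\Phi(I)=\Phi(I,\R^d).$$
It is additive in $S$, and nondecreasing and subadditive in $I$. Let $\mathcal W(I)$ be the closed $1$-neighborhood of $X(I)$. For non-overlapping $I$ and $I'$,
\begin{equation}\label{eq:overlap}
\Phi(I)\le\nu|\mathcal W(I)|,\qquad \Phi(I)+\Phi(I')\le\Phi(I\cup I')+\nu|\mathcal W(I)\cap\mathcal W(I')|.
\end{equation}

A \emph{piece} is a continuous path $\pi:[0,T]\to\R^d$ with $\pi_0=0$. Pieces are concatenated by joining their increments. A piece has duration $T$, displacement $D=\pi_T$, maximal level $M=\max_s\pi_s\cdot e$, and radius $\Delta=\max_s|\pi_s|$. Its distance from the Donsker--Varadhan shape is
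$$\sh(\pi)=\inf_x\mathsf d\Big(\frac1T\int_0^T\de_{(\pi_s-x)/T^{1/(d+2)}}\dd s,\ \varphi^2(y)\dd y\Big).$$

For $K>0$, the \emph{$K$-walk} is the sequence of successive distinct points of $K\mathbb Z$ visited by $\ell$. The pieces of $X$ between these visits are its \emph{segments}. Given the $K$-walk, the segments are independent. The conditional law of an upward segment is at most twice the law of $X[0,\tau_K]$, and that of a downward segment is at most twice the law of $X[0,\tau_{-K}]$.

\subsection{Organization of Paper}

In \autoref{sec:gates} we cut the path into independent pieces whose lengths have exponential tails. In \autoref{sec:joint} we bound the tail of their durations with the sharp constant, and identify the shape of a slow piece. Theorems \ref{thm:1} and \ref{thm:2} are proved in Sections \ref{sec:1} and \ref{sec:2}. Some remaining questions appear in \autoref{sec:end}, and the standard results we need are stated in \autoref{app}.

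\section{Gates and the Mass Gap}\label{sec:gates}

\subsection{Crossing costs}

Let $u(L)=E\exp\big(-\Phi([0,\tau_L],S(0,L))\big)$ and $Z(L)=E[e^{-\Phi_{\tau_L}}]$.

\begin{lem}\label{lem:u}
The random variable $\Phi([0,\tau_4],S(0,4))$ is unbounded. The limit \eqref{eq:hc} exists in $(0,\infty)$, and
$$e^{-h_cL}\le u(L)=e^{-h_cL+o(L)}.$$
\end{lem}

\begin{proof}
Suppose the path spends a unit interval of time within distance $1/2$ of a point $x$ of level $2$. Since $1-e^{-a}\ge a/2$ on $[0,1]$, this interval has cost at least $\frac\nu2\int(W\wedge1)>0$ in $B(x,3/2)$. Because $d\ge2$, there are arbitrarily many points of level $2$ at mutual distance more than $3$. By the support theorem, the path does this at each of them before $\tau_4$ with positive probability. This proves the first claim, and in particular $u(4)<1$.

The strong Markov property gives $u(L+L')\le u(L)u(L')$. By Lemma \ref{lem:tube} and \eqref{eq:overlap}, $u(L)\ge Z(L)\ge e^{-C(L+1)}$. Hence $-L^{-1}\log u(L)$ converges to its supremum, which lies in $(0,\infty)$.

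It remains to compare $u$ with $Z$. Consider successive attempts to go from level $2$ to level $L+2$ without hitting level $1$. The expected number of attempts, up to and including the first success, is $L+1$. The sausage of the successful attempt lies between levels $0$ and $L+3$. Summing over its index gives $u(L+3)\le(L+1)Z(L)$.
\end{proof}

Write $S_i=S(iK,(i+1)K)$. We call $S_i$ \emph{recrossed} once the $K$-walk has stepped from $(i+1)K$ to $iK$.

\begin{lem}\label{lem:back}
There are $K\in12\N$ and $c>0$ with the following property. Let $N\ge1$, and let $T\ge\tau_{NK}$ be the real time at which an almost surely finite stopping time of the $K$-walk occurs. Then
$$E\big[e^{-\Phi_T};\ \text{at least $N/8$ of $S_0,\dots,S_{N-1}$ are recrossed by time $T$}\big]\le e^{-(h_c+c)NK}.$$
\end{lem}

\begin{proof}
Condition on the $K$-walk, and cut $S_i$ into $K/4$ layers of width $4$. Let $a_j$ be the cost in layer $j$ of the first upward segment across $S_i$, and put $a=\sum_ja_j$. If $S_i$ is recrossed, take the first downward segment across it. Let $a_j'$ be the cost in layer $j$ of the part of this segment between its first visits to the top and the bottom of that layer. If $S_i$ is not recrossed, put $a_j'=0$. Then
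$$\Phi([0,T],S_i)\ge\Psi_i:=\sum_j\max(a_j,a_j').$$
The variable $\Psi_i$ depends only on the increments of the one or two segments just used, so the $\Psi_i$ are conditionally independent. The conditional mean of $e^{-\Psi_i}$ is always at most $2u(K)$.

Suppose $S_i$ is recrossed, and let $A=h_c+1$. Under the law of $X[0,\tau_{-K}]$ the $a_j'$ are i.i.d. By Lemma \ref{lem:u}, applied in the direction $-e$, each exceeds $8A+1$ with a probability $p>0$ that does not depend on $K$. If $a\le AK$, then at least $K/8$ layers have $a_j\le8A$. Each such layer with $a_j'\ge8A+1$ contributes at least $1$ to $\Psi_i-a$. So the conditional mean of $e^{-\Psi_i}$ is at most
$$e^{-AK}+4u(K)\big(1-p(1-e^{-1})\big)^{K/8}\le5u(K)e^{-c_1K},$$
where $c_1>0$ does not depend on $K$. The expectation in the lemma is therefore at most $(5u(K))^Ne^{-c_1KN/8}$. Now choose $K$ so large that $5u(K)\le e^{-(h_c-c_1/16)K}$.
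\end{proof}

\subsection{Gates}

The sausage has thickness, so the past and the future of the path always interact. We remove this interaction by keeping the obstacles in the picture and asking for a small empty ball.

\begin{definition}
Consider a path on $[0,T]$ together with the obstacles. A level $y\in\{0,6,12,\dots\}$ with $\tau_y\le T$ is a \textbf{gate} if, with $\xi=X_{\tau_y}$,
\begin{enumerate}[label=(G\arabic*)]
\item $|X_s-\xi|\le2$ for all $s\le\tau_y$ such that $\ell_s\ge y-1$;
\item $|X_s-\xi|\le2$ for all $s\in[\tau_y,T]$ such that $\ell_s\le y+1$;
\item there is no obstacle within distance $3$ of $\xi$.
\end{enumerate}
The set of gates is denoted by $\Gamma_T$. We put $b=e^{-\nu|B(0,3)|}$.
\end{definition}

With $B(\xi,3)$ taken closed, conditions (G1) and (G2) imply
\begin{equation}\label{eq:sep}
\mathcal W([0,\tau_y])\subset\{x\cdot e<y\}\cup B(\xi,3),\qquad\mathcal W([\tau_y,T])\subset\{x\cdot e>y\}\cup B(\xi,3).
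\end{equation}

\begin{prop}\label{prop:gap}
For all $L\ge0$ and all almost surely finite stopping times $T$ of $X$,
$$\EE\Big[e^{-\int_0^TV};\ \tau_L\le T,\ \Gamma_T\cap(0,L)=\emptyset\Big]\le Ce^{-(h_c+c)L}.$$
\end{prop}

\begin{proof}
Take $K$ from Lemma \ref{lem:back}. It suffices to treat $L=4nK$ with $n\ge1$. We work in two stages.

\stage{1. Discarding paths that backtrack}
Suppose the path returns to level $L/2$ during $[\tau_L,T]$. By the time of this return $2n$ slabs have been recrossed, so Lemma \ref{lem:back} with $N=4n$ gives the required bound. Otherwise a level $y_j=2jK+K/2$, $0\le j<n$, belongs to $\Gamma_T$ exactly when it belongs to $\Gamma_{\tau_L}$. We may therefore stop the path at $\tau_L$ and bound the weight of the event that no $y_j$ is a gate.

Let $C_j$ be the event that $S_{2j+1}$ is not recrossed by time $\tau_L$. By Lemma \ref{lem:back} again, we may restrict to the event $C$ that at least $n/2$ of $C_0,\dots,C_{n-1}$ occur.

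\stage{2. Creating gates}
For $0\le j<2n$, let $\omega_j$ be the piece of $X$ between $\tau_{2jK}$ and $\tau_{(2j+2)K}$. These pieces are i.i.d.\ under $P$, and $C_j$ depends only on the $\omega_i$ with $i>j$. Let $G_j$ be the event that $|\omega_j(s)-se|\le1/10$ for all $s$. On $C_j\cap G_j$, the level $y_j$ satisfies (G1) and (G2). Indeed, the times concerned all belong to $\omega_j$ and lie within $1.2$ of $\tau_{y_j}$.

Let $\mu$ be the probability measure $e^{-\Phi_{\tau_L}}\dd P/Z(L)$. Let $\Phi'$ and $\Phi''$ be the costs of the parts of the path before and after $\omega_j$. Neither depends on $\omega_j$. On $C_j$ these two parts have disjoint sausages, so $\Phi_{\tau_L}\ge\Phi'+\Phi''$. On $G_j$ we have $\Phi_{\tau_L}\le\Phi'+\Phi''+CK$. Hence, on $C_j$,
$$\mu(G_j\mid\omega_i,\ i\ne j)\ge p_K:=P(G_0)e^{-CK}>0.$$
Integrating out $\omega_0,\omega_1,\dots$ in this order gives
$$\mu\bigg[\prod_{j<n}\frac{1-b1_{C_j\cap G_j}}{1-bp_K1_{C_j}}\bigg]\le1.$$

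Given the path, weighting by $e^{-\int V}$ turns the obstacles into a Poisson process of intensity at most $\nu$. The balls in (G3) for different $y_j$ are disjoint, so they are empty independently, each with probability at least $b$. The weight of the event that $C$ occurs and no $y_j$ is a gate is thus at most
$$Z(L)\,\mu\Big[1_C\prod_{j<n}(1-b1_{C_j\cap G_j})\Big]\le Z(L)(1-bp_K)^{n/2}.$$
Since $Z(L)=e^{-h_cL+o(L)}$, the proposition follows.
\end{proof}

\subsection{Renewal decomposition}

Let $w_T=\exp(h_c\ell_T-\int_0^TV)$. Define the initial, interior, final and gateless measures on pieces by
\begin{align*}
\mi(\cdot)&=b^{-1/2}\textstyle\sum_{L}\EE\big[w_{\tau_L};\ \Gamma_{\tau_L}\setminus\{0\}=\{L\},\ X[0,\tau_L]\in\cdot\,\big],\\
\mq(\cdot)&=b^{-1}\textstyle\sum_{L}\EE\big[w_{\tau_L};\ \Gamma_{\tau_L}=\{0,L\},\ X[0,\tau_L]\in\cdot\,\big],\\
\mf_r(\cdot)&=b^{-1/2}\,\EE\big[w_r;\ \Gamma_r=\{0\},\ X[0,r]\in\cdot\,\big],\\
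\mn_r(\cdot)&=\EE\big[w_r;\ \Gamma_r\subset\{0\},\ X[0,r]\in\cdot\,\big].
\end{align*}
Here $L$ runs over $\{6,12,\dots\}$, and $\mf_r=0$ for $r<0$. From now on $\mm$ stands for any one of these measures, $|\mm|$ is its total mass, and all bounds are uniform in $r$. Splitting according to $\lfloor M\rfloor$ and using Proposition \ref{prop:gap}, we get
\begin{equation}\label{eq:Mtail}
\mm(M\ge x)\le Ce^{-cx},\qquad x\ge0.
\end{equation}

Let $\MM_t$ be the measure on finite sequences of pieces defined as follows. On sequences with one term it is $\mn_t$. On sequences $(\pi_0,\dots,\pi_{k+1})$, $k\ge0$, with durations $T_i$, it is
\begin{equation}\label{eq:M}
\mi(\mathrm d\pi_0)\,\mq(\mathrm d\pi_1)\cdots\mq(\mathrm d\pi_k)\,\mf_{t-T_0-\dots-T_k}(\mathrm d\pi_{k+1}).
\end{equation}

\begin{prop}\label{prop:renewal}
The image of $\MM_t$ under concatenation is $e^{h_c\ell_t-\Phi_t}\dd P$ on $\mathcal F_t$. Moreover, $\mq$ is a probability measure.
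\end{prop}

\begin{proof}
Let $y>0$ be a gate. By \eqref{eq:sep} and (G3), the path before $\tau_y$ feels only obstacles below level $y$, and the path after $\tau_y$ feels only obstacles above it. Before $\tau_y$ we have $\ell\le y$, and afterwards $\ell\ge y-2$. So whether a lower level is a gate depends only on the earlier path and the lower obstacles. The same holds for higher levels, the later path and the upper obstacles.

Now fix the set of positive gates and cut the path at their hitting times. The strong Markov property and the independence of the obstacles in disjoint slabs factorize the expectation. In each factor, only half of the ball in (G3) is required to be empty at each end that is a gate. Requiring the other half to be empty as well multiplies the factor by $b^{1/2}$, which explains the powers of $b$ above. Summing over the set of gates proves the first claim.

The same decomposition applies to paths stopped at $\tau_L$. For $z>0$ it gives
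$$\sum_{L\in6\N}z^Le^{h_cL}Z(L)=\hat n(z)+\hat\imath(z)\hat f(z)\sum_{k\ge0}\hat q(z)^k.$$
Here $\hat\imath(z)=\mi[z^M]$ and $\hat q(z)=\mq[z^M]$. The series $\hat n$ and $\hat f$ have as coefficients the masses of $\mn$ and $\mf$ with $\tau_L$ in place of $r$. By Proposition \ref{prop:gap}, all four series have radius of convergence greater than $1$. A straight path to level $6$ shows that $\hat\imath>0$, and the term $L=0$ shows that $\hat f>0$. By \eqref{eq:hc}, the left-hand side has radius of convergence exactly $1$. If $\hat q(1)<1$ it would converge at some $z>1$, and if $\hat q(1)>1$ it would diverge at some $z<1$. Hence $\hat q(1)=1$.
\end{proof}

\section{Partition Function Bounds for Slow Pieces}\label{sec:joint}

A piece that lasts for a time $t$ may also travel a distance of order $t^\al$, and the drift rewards it for doing so. We must show that the cost of travelling and the cost of waiting add up.

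\begin{prop}\label{prop:joint}
Let $A>0$. As $t\to\infty$, uniformly in $0\le L\le At^\al$,
\begin{equation}\label{eq:joint1}
E\big[e^{-\Phi_t};\tau_L\le t\big]\le\exp\big(-h_cL-(c_*-o(1))t^\al\big).
\end{equation}
For each $\ep_0>0$ there is $c'>0$, not depending on $A$, such that for large $t$ and the same $L$,
\begin{equation}\label{eq:joint2}
E\big[e^{-\Phi_t};\tau_L\le t,\ \sh(X[0,t])>\ep_0\big]\le\exp\big(-h_cL-(c_*+c')t^\al\big).
\end{equation}
\end{prop}

We begin with a consequence of the Faber--Krahn inequality. For a set $F$ of finite measure, let $x_F$ be a minimizer of $|F\triangle B(x,R_*)|$. Call a measurable function $g$ \emph{admissible} if $|g|\le1$ and $\int g\varphi^2=0$.

\begin{lem}\label{lem:FK}
For each $\ep\in(0,1)$ there are $\eta\in(0,1]$ and $\sigma>0$ with the following property. Suppose that $\nu|F|\le c_*+1$, $f\in C_c^\infty(\R^d)$, $\int f^2=1$ and $\int_{F^c}f^2\le\sigma$. Then for all admissible $g$,
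$$\frac12\int|\nabla f|^2+\nu|F|-\eta\int g(\cdot-x_F)f^2\ge c_*-\frac{\eta\ep}2.$$
\end{lem}

\begin{proof}
Write $\mathcal J=\frac12\int|\nabla f|^2+\nu|F|$. Consider a sequence of pairs $(f,F)$ as above, with $\sigma\to0$ and $\mathcal J$ bounded. The open set $\Omega=\{|f|>\sigma^{1/4}\}$ satisfies $|\Omega\setminus F|\le\sigma^{1/2}$. The function $(|f|-\sigma^{1/4})_+$ lies in $H_0^1(\Omega)$, and its squared $L^2$ distance from $|f|$ is at most $\sigma^{1/2}|F|+\sigma$. By \autoref{thm:FK},
$$\mathcal J\ge\lambda(\Omega)+\nu|\Omega|+\nu|F\setminus\Omega|-o(1)\ge c_*-o(1).$$

Suppose in addition that $\mathcal J\to c_*$. Then $|F\triangle\Omega|\to0$, and the volume and eigenvalue of $\Omega$ converge to those of $B(0,R_*)$. So \autoref{thm:FK} gives $|F\triangle B(x_F,R_*)|\to0$. The functions $f(\cdot+x_F)$ are bounded in $H^1$, and by the H\"older and Sobolev inequalities their mass outside $B(0,R_*)$ tends to $0$. They are therefore precompact in $L^2$. Every limit point lies in $H_0^1(B(0,R_*))$, has norm $1$, and has energy at most $\lambda(B(0,R_*))$, so it equals $\pm\varphi$. Thus $\|f^2(\cdot+x_F)-\varphi^2\|_1\to0$.

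It follows that we can choose $\eta$ and $\sigma$ so that $\mathcal J\le c_*+\eta$ forces this $L^1$ distance to be at most $\ep/4$. We then decrease $\sigma$ so that $\mathcal J\ge c_*-\eta\ep/4$ always holds. This proves the lemma when $\mathcal J\le c_*+\eta$. Otherwise it follows from $|g|\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:joint}]
Let $\rho=t^{1/(d+2)}$, so that $t/\rho^2=\rho^d=t^\al$. Let $\chi$ be the exit time from $\Lambda=B(0,t)$. Since $P(\chi\le t)\le Ce^{-ct}$, we may restrict to $\{\chi>t\}$. Fix $\ep\in(0,1)$ and an admissible $g$, and take $\eta$ and $\sigma$ from Lemma \ref{lem:FK}. We will choose a small $\de$, then a large $a$, and then let $t\to\infty$. There are three stages.

\stage{1. An eigenvalue bound}
Tile space by \emph{cubes} of side $a$, and group them into cubical \emph{blocks} of side $a\lfloor\rho/a\rfloor$. Keep only the blocks that meet $\Lambda$. A cube is \emph{empty} if the concentric cube of side $a-2$ contains no obstacle. A block is \emph{rich} if its empty cubes have total volume at least $\de\rho^d$. Let $\rho F$ be the union of the empty cubes that lie in rich blocks. Put
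$$V_1=V\wedge1,\qquad G(x)=-\eta\rho^{-2}g(x/\rho-x_F),\qquad\lambda_F=\rho^{-2}\max\Big(c_*-\nu|F|-\frac{\eta\ep}2,\,-\eta\Big).$$
We claim that the principal Dirichlet eigenvalue of $-\frac12\Delta+V_1+G$ in $\Lambda$ is at least $\lambda_F$.

Rescale space by $\rho$, and take $f\in C_c^\infty(\Lambda/\rho)$ with $\int f^2=1$. The rescaled quadratic form is always at least $-\eta$. So we need only consider the case in which $\nu|F|\le c_*+1$ and
$$\frac12\int|\nabla f|^2+\rho^2\int V_1(\rho\,\cdot)f^2\le c_*+1.$$
On a nonempty cube, $V_1$ has integral at least $\int(W\wedge1)$. If $\psi$ has mean $\bar\psi$ on such a cube, then $\bar\psi^2\int V_1\le2\int V_1\psi^2+2\int(\psi-\bar\psi)^2$. The Poincar\'e inequality then gives $\int\psi^2\le C_a\int(|\nabla\psi|^2+V_1\psi^2)$ on that cube. So the mass of $f^2$ on the rescaled nonempty cubes is at most $C_a'\rho^{-2}$.

In a block that is not rich, the rescaled empty cubes have volume less than $\de$. By H\"older's inequality and the embedding $H^1\subset L^{2d/(d-1)}$ on each rescaled block, the mass of $f^2$ on all such cubes is at most $C\de^{1/d}\|f\|_{H^1}^2$. Thus $\int_{F^c}f^2\le\sigma$ if $\de$ is small, independently of $a$, and $t$ is large. The claim now follows from Lemma \ref{lem:FK}.

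Let $\mathcal V=V+G-\lambda_F$, and note that $\mathcal V\ge V-(c_*+1)\rho^{-2}$. Since $V\ge V_1$, the claim and Lemma \ref{lem:semigroup} give
\begin{equation}\label{eq:semi}
\sup_{x\in\Lambda,\ s\ge0}E_x\Big[e^{-\int_0^s\mathcal V};\chi>s\Big]\le Ct^{d/2}.
\end{equation}

\stage{2. Extracting the crossing}
The obstacles are still fixed. In this proof we take $K=(\log t)^2$ and $n=\lfloor L/K\rfloor$. Let $V^{(i)}$ be the potential generated by the obstacles in $S(iK+3,(i+1)K)$, and set
$$H_i(x)=E_x\Big[\exp\Big(-\int_0^{\tau_{(i+1)K}}V^{(i)}\Big)\Big],\qquad Y_i=e^{-\rho}+\sup\{H_i(x):x\in\Lambda,\ x\cdot e=iK\}.$$
Start the path from a point $x\in\Lambda$ of level $iK$, and let $0=s_0<s_1<\cdots$ be the times of the $K$-walk. We have $P(s_1>s)\le Ce^{-cs/K^2}$. Splitting according to whether $s_1\le\rho^2$, we find for large $t$ that
$$E_x\Big[e^{-\int_0^{s_1}\mathcal V};\ s_1=\tau_{(i+1)K}\Big]\le CY_i.$$
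Also, $\mathcal V\ge-1$, and for each integer $k$ the conditional mean number of $s_j$ in $[k,k+1)$, given $\mathcal F_k$, is at most $C$. So \eqref{eq:semi} yields
$$\sum_jE_x\Big[e^{-\int_0^{s_j}\mathcal V};\ s_j\le t,\ s_j<\chi\Big]\le Ct^{d/2+1}.$$
Summing over the index of the last segment before $\tau=\tau_{(i+1)K}$, we obtain
$$E_x\Big[e^{-\int_0^{\tau}\mathcal V};\ \tau\le t,\ \tau<\chi\Big]\le Ct^{d/2+1}Y_i.$$
Apply the strong Markov property at $\tau_K,\dots,\tau_{nK}$, and use \eqref{eq:semi} for the remaining time. Since $(n+1)\log t=o(t^\al)$, we get
\begin{equation}\label{eq:quenched}
E\Big[e^{-\int_0^t(V+G)};\ \tau_L\le t<\chi\Big]\le e^{-\lambda_Ft+o(t^\al)}\prod_{i<n}Y_i.
\end{equation}

\stage{3. Averaging over the obstacles}
The function $H_i$ is nonnegative and harmonic below level $iK+2$. By Harnack's inequality, the supremum in $Y_i$ is at most $C$ times a sum of $H_i$ over $Ct^d$ deterministic points of level $iK$. At each of them $H_i$ has mean at most $u(K-3)$. Since $\log t=o(K)$, Lemma \ref{lem:u} gives $\EE Y_i\le e^{-h_cK+o(K)}$. Note also that $Y_i\le2$ and that $Y_i$ depends only on the obstacles in $S(iK,(i+1)K)$.

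Fix a possible value $F_0$ of $F$, and let $j\le|F_0|/\de$ be its number of rich blocks. On $\{F=F_0\}$, the cubes forming $\rho F_0$ are empty. This has probability $\exp(-\nu(1-2/a)^d|F_0|\rho^d)$, and it is independent of the $Y_i$ whose slabs miss the $j$ blocks. At most $Cj\rho/K$ slabs meet these blocks. So the contribution of $F_0$ to the mean of \eqref{eq:quenched} is at most
$$\exp\big(-h_cL+Cj\rho-\nu(1-2/a)^d|F_0|\rho^d-\lambda_{F_0}t+o(t^\al)\big).$$
There are at most $N^j$ values $F_0$ with $j$ rich blocks, where $N=Ct^d2^{(\rho/a)^d}$. Hence $\sum_{F_0}(2N)^{-j}\le2$. Since $d\ge2$, for large $t$ we have
$$(2Ne^{C\rho})^j\le e^{j(\rho/a)^d}\le\exp\big(|F_0|\rho^d/(\de a^d)\big).$$
Put $\nu_a=\nu(1-2/a)^d-1/(\de a^d)$. The sum over $F_0$ is then at most
$$2\exp\Big(-h_cL-t^\al\inf_{x\ge0}\Big\{\nu_ax+\max\Big(c_*-\nu x-\frac{\eta\ep}2,-\eta\Big)\Big\}+o(t^\al)\Big).$$
As $a\to\infty$, the infimum tends to $c_*-\eta\ep/2$. So for a suitable $a$ and all large $t$,
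\begin{equation}\label{eq:tilted}
\EE\Big[e^{-\int_0^t(V+G)};\ \tau_L\le t<\chi\Big]\le\exp\big(-h_cL-(c_*-\tfrac34\eta\ep)t^\al\big).
\end{equation}

Taking $g=0$ and $\ep$ arbitrarily small proves \eqref{eq:joint1}. For \eqref{eq:joint2}, the definition of the vague topology provides $\ep>0$ and finitely many admissible functions with the following property: a probability measure at distance more than $\ep_0$ from $\varphi^2(y)\dd y$ gives integral at least $\ep$ to one of them. If $\sh(X[0,t])>\ep_0$, this applies to the occupation measure of $X/\rho-x_F$. For the corresponding $g$ we then have $-\int_0^tG\ge\eta\ep t^\al$. Now \eqref{eq:tilted} and a union bound give \eqref{eq:joint2} with $c'=\eta\ep/8$.
\end{proof}

\begin{cor}\label{cor:tails}
As $s\to\infty$,
\begin{equation}\label{eq:Ttail}
\mm(T\ge s)\le e^{-(c_*-o(1))s^\al}.
\end{equation}
For each $\ep_0>0$ there is $c'>0$ such that, for large $s$,
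\begin{equation}\label{eq:shtail}
\mm(T\ge s,\ \sh>\ep_0)\le e^{-(c_*+c')s^\al}.
\end{equation}
Finally, for all $x,s>0$,
\begin{equation}\label{eq:Dtail}
\mm(\Delta\ge x,\ T\le s)\le Ce^{-cx^2/s},\qquad\mm(T+\Delta\ge x)\le Ce^{-cx^\al}.
\end{equation}
\end{cor}

\begin{proof}
Consider pieces with $T\in[j,j+1)$. By \eqref{eq:Mtail}, those with $M\ge Aj^\al$ have mass at most $Ce^{-2c_*j^\al}$ if $A$ is large. A piece with $\lfloor M\rfloor=L$ can be continued until time $j+1$ while staying within distance $1$ of its endpoint. This has probability at least $c$ and cost at most $C$. Therefore
$$\mm\big(T\in[j,j+1),\ \lfloor M\rfloor=L\big)\le Ce^{h_cL}E\big[e^{-\Phi_{j+1}};\tau_L\le j+1\big].$$
The continuation changes $\sh$ by $o(1)$, uniformly, because the sub-probability measures are vaguely compact. Summing Proposition \ref{prop:joint} over $L$ and $j$ gives \eqref{eq:Ttail} and \eqref{eq:shtail}.

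For any $y>0$, we have
$$\mm(\Delta\ge x,\ T\le s)\le\mm(M\ge y)+Ce^{(h_c+1)y}P\Big(\sup_{r\le s}|X_r|\ge x\Big).$$
Taking $y$ to be a small multiple of $x^2/s$ gives the first bound in \eqref{eq:Dtail}. The second follows from the first with $s=x$, together with \eqref{eq:Ttail}.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:1}

Let $\pi_0,\pi_1,\dots$ be independent pieces, the first with law $\mi/|\mi|$ and the others with law $\mq$. Let $Q$ be the law of their concatenation. We also write $Q[\cdot]$ for expectation over the pieces. By \eqref{eq:Dtail}, we may define
$$m=\mq[T],\qquad v=\mq[D]/m,\qquad\Sigma=\operatorname{Cov}_\mq(D-vT)/m.$$
Since $D\cdot e\ge6$, we have $v\cdot e>0$. If $W$ is radial, the construction commutes with orthogonal maps, which gives the last assertion of the theorem.

Under $P$, the pair formed by $\tau_L$ and the component of $X_{\tau_L}$ orthogonal to $e$ has a density. The same is therefore true under $\mq$ on each event $\{M=L\}$. In particular $T$ has a density. If $x\cdot(D-vT)=0$ almost surely, it follows that $x$ is parallel to $e$ and $x\cdot v=0$, so $x=0$. Thus $\Sigma$ is positive definite.

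\begin{proof}[Proof of parts 1 and 2]
Let $F(r)=|\mf_r|$. By Corollary \ref{cor:tails}, $F(r)+|\mn_r|\le Ce^{-cr^\al}$. Paths that stay in the unit ball show that $F(r)>0$ for $r\ge0$. By \autoref{thm:renewal}, the function
$$H(r)=\sum_{k\ge0}Q\big[F(r-T_1-\dots-T_k)\big]$$
is bounded and tends to $H_\infty=m^{-1}\int F>0$ as $r\to\infty$.

Let $t_k=T_0+\dots+T_k$ and $\kappa=\min\{k:t_k\ge t-r\}$. An event $A\in\mathcal F_{t-r}$ is determined by $\pi_0,\dots,\pi_\kappa$. Expand $Z_t^{h_c}Q_t^{h_c}(A)$ using Proposition \ref{prop:renewal}. The terms with $k\ge\kappa$ sum to
$$|\mi|\,Q\big[1_AH(t-t_\kappa)\big].$$
The expected number of $t_k$ in a unit interval is bounded. So the other terms, including $\mn_t$, sum to at most $C\sum_{j\ge r-1}e^{-cj^\al}$. For the same reason,
$$Q\big(t_\kappa-(t-r)>x\big)\le Q(T_0>x)+C\sum_{j\ge0}\mq(T>x+j),$$
so the overshoot is tight. Hence $Z_t^{h_c}Q_t^{h_c}(A)-|\mi|H_\infty Q(A)\to0$ as $r\to\infty$, uniformly in $t\ge r$ and $A$. Taking $A$ to be the whole space proves part 1, and part 2 follows.
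\end{proof}

\begin{proof}[Proof of part 3]
Under $Q$, the invariance principle is \autoref{thm:FCLT}. Part 2 with $r=t^{1/4}$ transfers it to $Q_t^{h_c}$ on $[0,t-r]$. For the remaining time we use $\Phi_t\ge\Phi_{t-r}$, the Markov property, and the Cauchy--Schwarz inequality:
$$Q_t^{h_c}\Big(\sup_{t-r\le s\le t}|X_s-X_{t-r}|>t^{1/3}\Big)\le\frac{Z_{t-r}^{h_c}}{Z_t^{h_c}}E\Big[e^{h_c\ell_r};\sup_{s\le r}|X_s|>t^{1/3}\Big]\le Ce^{h_c^2t^{1/4}-ct^{5/12}}.$$
This tends to $0$.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:2}

Let $\mathcal P=\{|X_t-z_t|\le1\}$. Let $\mathbf Q_t$ be the probability measure on sequences of pieces that is proportional to $e^{-h_c\ell_t}1_{\mathcal P}\dd\MM_t$. Its image under concatenation is $Q_{t,z_t}$. Since $|\ell_t-z_t\cdot e|\le1$ on $\mathcal P$,
\begin{equation}\label{eq:compare}
\log Z_{t,z_t}=-h_cz_t\cdot e+\log\MM_t(\mathcal P)+O(1),\qquad\mathbf Q_t(A)\le e^{2h_c}\frac{\MM_t(A\cap\mathcal P)}{\MM_t(\mathcal P)}.
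\end{equation}

\begin{proof}[Proof of \autoref{thm:2}]
There are four stages.

\stage{1. Lower bound on the partition function}
Fix $\ep>0$. We prescribe the path on three consecutive time intervals and use the subadditivity of $\Phi$.

On $[0,\te t]$ we require $|X_{\te t}-z_t|\le\ep t^\al$. Since $\al\ge1/2$, \autoref{thm:1} shows that this event has mass bounded away from $0$ under $e^{h_c\ell_{\te t}-\Phi_{\te t}}\dd P$.

For the next $t'=(1-\te)t-\ep t^\al$ units of time, the path stays within distance $R_*t'^{1/(d+2)}$ of $X_{\te t}$. By Lemma \ref{lem:tube} and \eqref{eq:overlap}, this contributes a factor $\exp(-(c_*+o(1))t'^\al)$.

The path is now within distance $2\ep t^\al$ of $z_t$. During the last $\ep t^\al$ units of time, it follows the straight line to $z_t$ to within distance $1$. This contributes a factor $e^{-C\ep t^\al}$.

Over the last two intervals $h_c\ell$ changes by at most $C\ep t^\al$. As $\ep$ is arbitrary,
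\begin{equation}\label{eq:lower}
\MM_t(\mathcal P)\ge\exp\big(-(c_*(1-\te)^\al+o(1))t^\al\big).
\end{equation}

\stage{2. The short pieces run at velocity $v$}
On $\mathcal P$, the gateless term has mass at most $Ce^{-ct}$ by \eqref{eq:Mtail}. In the other terms the last gate is at level at most $\ell_t+2$, so $k\le Ct$.

For an interior piece, let $\zeta\in(0,T]$ be its exit time from $B(0,2)$, and let $m'=\mq[\zeta]$. Set $\zeta=0$ for the two end pieces. Under $\mq$, the vector $\Xi=(T-m,\ D-mv,\ \zeta-m')$ is centered. Fix $\ep\in(0,1/2)$. For a $\de\in(0,\ep)$ to be chosen, call a piece \emph{short} if $T+\Delta\le\de t$ and \emph{long} otherwise.

Let $\xi$ be a coordinate of $\Xi1_{\{\text{short}\}}$, and let $\gamma=\pm At^{\al-1}$. Then
$$|\gamma\xi|\le o(1)+CA\de^{1-\al}(T+\Delta)^\al.$$
By \eqref{eq:Dtail}, the mean of $\xi$ decays faster than any power of $t$. If $\de$ is small enough in terms of $A$, then \eqref{eq:Dtail} and the inequality $e^x\le1+x+x^2e^{|x|}$ give $\mq[e^{\gamma\xi}]\le1+C\gamma^2$. Since $t\gamma^2=o(t^\al)$, Chernoff's bound shows that a sum of at most $Ct$ independent copies of $\xi$ exceeds $\ep t$ in absolute value with probability at most $\exp(-(A\ep-o(1))t^\al)$. We take $A=2c_*/\ep$ and fix $\de$ accordingly.

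Let $\mathcal G\subset\mathcal P$ be the event that there is a positive gate, that all partial sums over the interior pieces of each such $\xi$ are at most $\ep t$ in absolute value, and that every piece has $\Delta\le\ep\de t$. The measures $\mi$ and $\mf_r$ have bounded mass. So \eqref{eq:M}, \eqref{eq:Dtail} and a union bound give, for large $t$,
\begin{equation}\label{eq:bad}
\MM_t(\mathcal P\setminus\mathcal G)\le e^{-c_*t^\al}.
\end{equation}
This is negligible compared with \eqref{eq:lower}.

On $\mathcal G$, each long piece has $T\ge\de t/2$. So there are at most $2/\de$ of them, and their radii sum to at most $2\ep t$. Also, for large $t$ and uniformly in $j\le k+1$,
\begin{equation}\label{eq:short}
\sum_{i\le j,\ \pi_i\text{ short}}(T_i,D_i,\zeta_i)=j\,(m,mv,m')+O(\ep t).
\end{equation}
Here and below the implied constants do not depend on $\ep$ or $\de$. The total displacement is $\te vt+O(1)$ and the total duration is $t$. Hence, on $\mathcal G$,
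\begin{equation}\label{eq:long}
km=\te t+O(\ep t),\qquad\sum_{\pi_i\text{ long}}T_i=(1-\te)t+O(\ep t).
\end{equation}

\stage{3. There is exactly one ball}
Specify $k$, the indices of the long pieces, and the integer parts $s_1,\dots,s_n$ of their durations. Since $n\le2/\de$, there are only polynomially many choices. By \eqref{eq:M} and \eqref{eq:Ttail}, each choice has mass at most
\begin{equation}\label{eq:cost}
\exp\Big(-c_*\sum_is_i^\al+o(t^\al)\Big).
\end{equation}
By \eqref{eq:long}, $\sum_is_i^\al\ge(\sum_is_i)^\al\ge(1-\te-C\ep)^\al t^\al$. Together with \eqref{eq:compare}, \eqref{eq:lower} and \eqref{eq:bad}, this proves part 1.

Let $J$ be the index of the piece of greatest duration. It is almost surely unique, because $T_0,\dots,T_k$ have a joint density. Fix $\ep'\in(0,1-\te)$. If $\mathcal G$ occurs and $T_J\le(1-\te-\ep')t$, then
$$\sum_is_i^\al\ge T_J^{\al-1}\sum_is_i\ge(1-\te-\ep')^{\al-1}(1-\te-C\ep)\,t^\al.$$
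For small $\ep$, the coefficient of $t^\al$ is strictly greater than $(1-\te)^\al$. Comparing \eqref{eq:cost} with \eqref{eq:lower}, we see that $\mathbf Q_t(T_J\le(1-\te-\ep')t)\to0$. Since $\ep$ and $\ep'$ can be taken arbitrarily small, \eqref{eq:short} and \eqref{eq:long} now give the following, with all errors $o(t)$ in $\mathbf Q_t$-probability and uniform in $j\le k+1$:
\begin{equation}\label{eq:picture}
\begin{gathered}
T_J=(1-\te)t+o(t),\qquad km=\te t+o(t),\qquad\max_i\Delta_i=o(t),\\
\sum_{i\le j,\ i\ne J}(T_i,D_i,\zeta_i)=j\,(m,mv,m')+o(t).
\end{gathered}
\end{equation}
With $U_t=J/(k+1)$, it follows that
\begin{equation}\label{eq:profile}
\sup_{0\le s\le1}|X_{st}/t-p_{U_t}(s)|\longrightarrow0\quad\text{in $\mathbf Q_t$-probability.}
\end{equation}

Next fix $\ep_0>0$ and take $c'$ from \eqref{eq:shtail}. The $\MM_t$-mass of the pinned sequences that contain a piece with $T\ge(1-\te-\ep')t$ and $\sh>\ep_0$ is at most
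$$Ct^2\exp\big(-(c_*+c')(1-\te-\ep')^\al t^\al\big).$$
For small $\ep'$, this is negligible compared with \eqref{eq:lower}. Hence $\sh(\pi_J)\to0$ in probability. By \eqref{eq:picture}, $T_J/t\to1-\te$ and $T_J^{1/(d+2)}/r_t\to1$. Also by \eqref{eq:picture}, the other pieces spend a time $o(t)$ in any ball of radius $O(r_t)$, uniformly in its center. This proves part 3.

\stage{4. The ball is uniformly located}
Given $k$, the interior pieces are exchangeable under $\mathbf Q_t$, because both \eqref{eq:M} and $X_t$ are symmetric in them. So given $k$ and the event $\{1\le J\le k\}$, the index $J$ is uniform on $\{1,\dots,k\}$. Since $k\to\infty$ in probability, part 2 will follow from \eqref{eq:profile} once we show that
\begin{equation}\label{eq:ends}
\mathbf Q_t\big(J\in\{0,k+1\}\big)\longrightarrow0.
\end{equation}
The tail bounds are too coarse for this, since they only see factors of size $e^{ct^\al}$. We use cyclic shifts instead.

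Let $\Theta_sX$ be the path obtained by running first the increments of $X$ on $[s,t]$ and then those on $[0,s]$. These maps define an action of $\R/t\mathbb Z$ that preserves $P$ and $X_t$. Call $s$ \emph{good} if
$$|\mathcal W([0,s])\cap\mathcal W([s,t])|\le|B(0,3)|.$$
For good $s$, subadditivity and \eqref{eq:overlap} give
\begin{equation}\label{eq:shift}
e^{-\Phi_t(X)}\le b^{-1}e^{-\Phi_t(\Theta_sX)}.
\end{equation}
By \eqref{eq:sep}, the first $\zeta_i$ units of time of each interior piece $\pi_i$ are good. Let $\mathcal H$ be the event that the good times have measure at least $c_2t$, where $c_2=\te m'/(2m)$. By \eqref{eq:picture}, $Q_{t,z_t}(\mathcal H)\to1$.

Let $A_\ep$ be the set of paths within uniform distance $\ep t$ of $tp_0(\cdot/t)$ or of $tp_1(\cdot/t)$. We claim that for every path $\omega$,
\begin{equation}\label{eq:count}
|\{s\in[0,t]:\Theta_s^{-1}\omega\in A_\ep\}|\le C\ep t.
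\end{equation}
Let $\bar p$ be one of the two profiles. Each $\Theta_s$ is linear, with norm at most $3$ for the uniform norm. So if $\Theta_s^{-1}\omega$ and $\Theta_{s'}^{-1}\omega$ are both within $\ep t$ of $\bar p$, then $\|\Theta_{s-s'}\bar p-\bar p\|_\infty\le4\ep t$. On the other hand, the derivative of $\bar p$ is $v$ times the indicator of an arc of length $\te t$ in $\R/t\mathbb Z$. Therefore
$$\|\Theta_{s-s'}\bar p-\bar p\|_\infty\ge\tfrac12|v|\min\big(\operatorname{dist}(s-s',t\mathbb Z),\ \te t,\ (1-\te)t\big).$$
For small $\ep$ this forces $\operatorname{dist}(s-s',t\mathbb Z)\le C\ep t$, which proves \eqref{eq:count}.

Using \eqref{eq:shift}, the invariance of $P$ and $\mathcal P$, and then \eqref{eq:count}, we get
$$c_2t\,Q_{t,z_t}(A_\ep\cap\mathcal H)\le\int_0^tQ_{t,z_t}(X\in A_\ep,\ s\text{ good})\dd s\le b^{-1}\int_0^tQ_{t,z_t}(\Theta_s^{-1}X\in A_\ep)\dd s\le C\ep t.$$
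By \eqref{eq:profile}, the upper limit of the probability in \eqref{eq:ends} is at most $C\ep$. Letting $\ep\to0$ proves \eqref{eq:ends} and completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:end}

\autoref{thm:2} identifies the ball through its occupation measure. It does not say that the path stays inside the ball between its first and last visits. Confinement of this kind is known when there is no macroscopic chain \cite{Sz91,Po,DFSX}, and it is natural to expect it here too. We have also not determined the fluctuations of the two strands, or of the duration of the stop, under the pinned measure.

The prediction of \cite{HZ} was made for polymers with excluded volume, and our proof does not cover them. The subadditivity of $\Phi$, which expresses pure attraction, is used to create gates, to prove \eqref{eq:lower}, and to obtain \eqref{eq:shift}.

\appendix
\section{Appendix}\label{app}

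\subsection{Brownian estimates}

\begin{lem}\label{lem:tube}
For $R,t>0$ and $w\in\R^d$,
$$P\big(|X_s-sw|\le R\text{ for all }s\le t\big)\ge\exp\big(-\lambda(B(0,R))\,t-\tfrac12|w|^2t\big).$$
\end{lem}

\begin{proof}
For $w=0$ this holds because the ground state of a ball is maximal at the center. The general case follows from the Cameron--Martin formula, Jensen's inequality and symmetry.
\end{proof}

\begin{lem}\label{lem:semigroup}
Let $\Lambda$ be a ball and let $U\ge-1$ be bounded. Suppose the principal Dirichlet eigenvalue of $-\frac12\Delta+U$ in $\Lambda$ is nonnegative. If $\chi$ is the exit time from $\Lambda$, then for all $x$ and $s$,
$$E_x\big[e^{-\int_0^sU};\chi>s\big]\le C_d\big(1+|\Lambda|^{1/2}\big).$$
\end{lem}

\begin{proof}
For $s\le1$ this is clear. For $s>1$, the Feynman--Kac semigroup at time $s-1$ is a contraction of $L^2(\Lambda)$. At time $1$ it maps $L^2$ to $L^\infty$ with norm at most $C_d$.
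\end{proof}

\subsection{The Faber--Krahn inequality}

\begin{thm}[Brasco--De Philippis--Velichkov \cite{BDV}]\label{thm:FK}
There is $c_d>0$ such that for every open set $\Omega\subset\R^d$ of finite positive measure, with $B$ a ball of the same measure,
$$|\Omega|^{2/d}\big(\lambda(\Omega)-\lambda(B)\big)\ge c_d\Big(\inf_{x}\frac{|\Omega\triangle(x+B)|}{|\Omega|}\Big)^2.$$
\end{thm}

\subsection{Renewal theory}

The first result is the key renewal theorem for spread-out distributions, see Section VI.1 of \cite{As}. The second follows from Donsker's theorem and a random change of time, see Section 14 of \cite{Bi}.

\begin{thm}\label{thm:renewal}
Let $T_1,T_2,\dots$ be positive i.i.d.\ random variables with a density and finite mean $m$. Let $F$ be a bounded integrable function that vanishes on $(-\infty,0)$ and tends to $0$ at infinity. Then $\sum_{k\ge0}E\,F(r-T_1-\dots-T_k)$ is bounded in $r$ and tends to $m^{-1}\int F$ as $r\to\infty$.
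\end{thm}

\begin{thm}\label{thm:FCLT}
Let $X$ be the concatenation of an initial piece and a sequence of i.i.d.\ pieces with $T>0$ and $E[T^2+\Delta^2]<\infty$. Put $v=ED/ET$. Then $\big((X_{st}-stv)/\sqrt t:0\le s\le1\big)$ converges weakly to Brownian motion with covariance $\operatorname{Cov}(D-vT)/ET$.
\end{thm}

\begin{thebibliography}{DFSX20}

\bibitem[Asm03]{As} S.~Asmussen, \emph{Applied probability and queues}, 2nd ed., Springer, New York, 2003.

\bibitem[Bil99]{Bi} P.~Billingsley, \emph{Convergence of probability measures}, 2nd ed., Wiley, New York, 1999.

\bibitem[Bol94]{Bo} E.~Bolthausen, \emph{Localization of a two-dimensional random walk with an attractive path interaction}, Ann. Probab. \textbf{22} (1994), 875--918.

\bibitem[BDV15]{BDV} L.~Brasco, G.~De~Philippis, and B.~Velichkov, \emph{Faber--Krahn inequalities in sharp quantitative form}, Duke Math. J. \textbf{164} (2015), 1777--1831.

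\bibitem[CI02]{CI} M.~Campanino and D.~Ioffe, \emph{Ornstein--Zernike theory for the Bernoulli bond percolation on $\mathbb Z^d$}, Ann. Probab. \textbf{30} (2002), 652--682.

\bibitem[CC86]{CC} J.~T. Chayes and L.~Chayes, \emph{Ornstein--Zernike behavior for self-avoiding walks at all noncritical temperatures}, Comm. Math. Phys. \textbf{105} (1986), 221--238.

\bibitem[DFSX20]{DFSX} J.~Ding, R.~Fukushima, R.~Sun, and C.~Xu, \emph{Biased random walk conditioned on survival among Bernoulli obstacles: subcritical phase}, Comm. Math. Phys. (2020), arXiv:1904.07433.

\bibitem[DV75]{DV} M.~D. Donsker and S.~R.~S. Varadhan, \emph{Asymptotics for the Wiener sausage}, Comm. Pure Appl. Math. \textbf{28} (1975), 525--565.

\bibitem[EL87]{EL} T.~Eisele and R.~Lang, \emph{Asymptotics for the Wiener sausage with drift}, Probab. Theory Related Fields \textbf{74} (1987), 125--140.

\bibitem[GP82]{GP} P.~Grassberger and I.~Procaccia, \emph{Diffusion and drift in a medium with randomly distributed traps}, Phys. Rev. A \textbf{26} (1982), 3686--3688.

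\bibitem[HZ91]{HZ} A.~Halperin and E.~B. Zhulina, \emph{On the deformation behaviour of collapsed polymers}, Europhys. Lett. \textbf{15} (1991), 417--421.

\bibitem[IV12]{IV} D.~Ioffe and Y.~Velenik, \emph{Self-attractive random walks: the case of critical drifts}, Comm. Math. Phys. \textbf{313} (2012), 209--235.

\bibitem[KS17]{KS} M.~Kolb and M.~Savov, \emph{Conditional survival distributions of Brownian trajectories in a one dimensional Poissonian environment in the critical case}, Electron. J. Probab. \textbf{22} (2017), Paper No.~14.

\bibitem[KM12]{KM} E.~Kosygina and T.~Mountford, \emph{Crossing velocities for an annealed random walk in a random potential}, Stochastic Process. Appl. \textbf{122} (2012), 277--304.

\bibitem[MG02]{MG} V.~Mehra and P.~Grassberger, \emph{Transition to localization of biased walkers in a randomly absorbing environment}, Phys. D \textbf{168--169} (2002), 244--257.

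\bibitem[Nag69]{Na} A.~V. Nagaev, \emph{Integral limit theorems taking large deviations into account when Cram\'er's condition does not hold. I}, Theory Probab. Appl. \textbf{14} (1969), 51--64.

\bibitem[Pov99]{Po} T.~Povel, \emph{Confinement of Brownian motion among Poissonian obstacles in $\R^d$, $d\ge3$}, Probab. Theory Related Fields \textbf{114} (1999), 177--205.

\bibitem[Szn91]{Sz91} A.-S. Sznitman, \emph{On the confinement property of two-dimensional Brownian motion among Poissonian obstacles}, Comm. Pure Appl. Math. \textbf{44} (1991), 1137--1170.

\bibitem[Szn95]{Sz95} A.-S. Sznitman, \emph{Annealed Lyapounov exponents and large deviations in a Poissonian potential. I, II}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{28} (1995), 345--370, 371--390.

\bibitem[Szn98]{Sz98} A.-S. Sznitman, \emph{Brownian motion, obstacles and random media}, Springer, Berlin, 1998.

\end{thebibliography}
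\end{document}
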